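\documentclass[10pt,a4paper,twoside]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Kolmogorov scaling and intermittency of the stationary distributions for a family of stochastic dyadic models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We study quadratic, energy conserving shell models with nearest neighbour couplings of Novikov and Obukhov type, driven by a white noise on the first shell alone. When the Novikov couplings dominate, we prove that all stationary distributions obey Kolmogorov's law $\zeta_p=p/3$ for $p\le 3$, with two-sided bounds that are uniform in the viscosity. When, in addition, the two couplings alternate strongly enough along the chain, we prove that the higher moments scale anomalously in the inviscid limit: $1\le\zeta_p\le 1+(p-1)h$ for $p\ge3$, with an explicit $h<1/3$ that can be made arbitrarily small.
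\end{abstract}

\section{Introduction}

In a fluid stirred at large scales, energy crosses a wide range of intermediate scales at a constant mean rate before viscosity removes it. Kolmogorov's theory predicts that, in this range, the $p$-th moment of the velocity fluctuations at wave number $k$ behaves like $k^{-\zeta_p}$, with $\zeta_p=p/3$. Experiments confirm $\zeta_3=1$, but they give $\zeta_p<p/3$ for large $p$ \cite{Fri95}. Deriving this anomalous scaling, or intermittency, from the equations of motion is a central open problem of the subject.

Shell models keep one or two variables for each scale, together with a quadratic nonlinearity that conserves energy. The two possible couplings between neighbouring variables are due to Desnianskii and Novikov \cite{DeNo74} and to Obukhov \cite{Obu71}; see also \cite{KaPa05,KiZl05}. Simulations of the mixed Obukhov--Novikov model display intermittency, which has long been attributed to pulses that run to small scales with more than the Kolmogorov amplitude \cite{Sig78,Nak88,DoGi98}. Singular solutions of several shell models have been constructed or announced \cite{Tao16,ChDaPa26,Kim26}, but such results give no information on stationary statistics. Anomalous exponents have been obtained rigorously for a discrete-time model \cite{Mai21} and for a steady solution of an inhomogeneous tree model \cite{BiMo17}. Perturbative computations can be found in \cite{MaTh26,Mai26}.

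In this paper we consider the system
\begin{equation}\label{model}
du_j=\left[u_{j-1}(\alpha_{j-1}u_{j-1}+\beta_{j-1}u_j)-u_{j+1}(\alpha_ju_j+\beta_ju_{j+1})-\nu k_j^2u_j\right]dt+\sigma\mathbf 1_{\{j=0\}}\,dW(t)
\end{equation}
for $j\ge0$. Here $u_{-1}=0$, $k_j=\lambda^j$ with $\lambda>1$, $\nu\ge0$, $\sigma>0$, and $W$ is a real Brownian motion. The Novikov coefficients $\alpha_j$ and the Obukhov coefficients $\beta_j$ are
\begin{equation}\label{coefficients}
(\alpha_j,\beta_j)=\left\{\begin{array}{ll}k_j\,(\delta\alpha,\beta)&\mbox{ for $j$ even}\\ k_j\,(\alpha,\delta\beta)&\mbox{ for $j$ odd,}\end{array}\right.
\qquad\alpha>0,\quad 0\le\beta\le\lambda^{1/3}\alpha,\quad 0<\delta\le1.
\end{equation}
For $\delta=1$ this is the classical Obukhov--Novikov model. For $\delta<1$ the two couplings alternate, and \eqref{model} is a scale invariant model with two real variables per shell. In every case the nonlinearity has a constant flux equilibrium of size $k_j^{-1/3}$, so no anomalous exponent is built into the coefficients. The bound on $\beta$ says that, at this equilibrium, the Novikov terms carry at least half of the flux.

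The case $\delta=\alpha=1$, $\beta=\nu=0$, $\lambda=2^c$ is the stochastic inviscid dyadic model of Friedlander, Glatt-Holtz and Vicol \cite{FrGHVi16}. They constructed stationary solutions with mean flux $\sigma^2/2$ and $\E u_j^2\le Ck_j^{-2/3}$, and they proved the dissipation anomaly for $c\in[1,2)$. Andreis, Barbato, Collet, Formentin and Provenzano \cite{ABCFP14} then showed that the positive stationary distribution is unique for $c\in[1,3)$. These works rely on the positivity of the solutions, as does the deterministic theory in \cite{ChFr09,ChFrPa10,BaMo13}. When $\beta>0$ positivity is lost and energy can flow in both directions.

Our object is the behaviour of the stationary structure functions
\[
S_p(j):=\E\left(u_j^2+u_{j+1}^2\right)^{p/2}.
\]
For all parameters in \eqref{coefficients}, and for every stationary solution with $\nu>0$, we prove that
\begin{equation}\label{intro:K41}
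S_p(j)\asymp\left(\sigma^2/k_j\right)^{p/3}\qquad\mbox{for }0<p\le3
\end{equation}
throughout the inertial range, uniformly in $\nu$. Our main result is that this law can fail at higher orders. Let $0<\beta<\lambda^{1/3}\alpha$ and suppose that
\begin{equation}\label{def:h}
h_0:=\frac{1}{2\log\lambda}\,\log\frac{\lambda^2\alpha^2+\beta^2}{2\lambda\alpha\beta}<h<\frac13 .
\end{equation}
If $\delta$ is small enough, then every inviscid limit of stationary solutions satisfies
\begin{equation}\label{intro:anomaly}
k_j^{-1-(p-1)h}\lesssim\sigma^{-2p/3}S_p(j)\lesssim k_j^{-1}\qquad\mbox{for all }p\ge3,\ j\ge0 .
\end{equation}
When $\alpha=\beta$, one has $h_0<1/3$ for all $\lambda\in(1,7]$, and $h_0\to0$ as $\lambda\to1$. Thus the order three in \eqref{intro:K41} cannot be raised within the family.

The paper is divided into two parts.\\
\emph{Section~\ref{sect:pathwise}.} We work with a single inviscid trajectory. In Subsection~\ref{subsect:relative} we prove a relative energy inequality with respect to the Kolmogorov equilibria. It extends the computation of \cite{ChFrPa10} to solutions of arbitrary sign. In Subsection~\ref{subsect:regularity} we show that a trajectory which is close to equilibrium at one scale is close to it at all smaller scales. In Subsection~\ref{subsect:pulses} we prove that a large value of $u_0$ over such a quiet state launches a pulse, which visits every even shell $j$ with amplitude at least $k_j^{-h}$. The main difficulty is that the small scales keep evolving while the pulse approaches, and they could produce bursts that destroy it. The regularity result rules this out.\\
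\emph{Section~\ref{sect:stationary}.} We turn to stationary solutions. In Subsection~\ref{subsect:K41} we prove \eqref{intro:K41} (Theorem~\ref{thm:K41}). The positivity of the energy flux is replaced by that of a quadratic momentum flux. In Subsection~\ref{subsect:limit} we let $\nu\to0$, and we deduce two-sided Kolmogorov bounds for the stationary distribution of \cite{ABCFP14}. In Subsection~\ref{subsect:anomaly} we show that the noise launches pulses with positive probability, which gives \eqref{intro:anomaly} (Theorem~\ref{thm:anomaly}).

\medskip
We know of no earlier proof of anomalous scaling for the stationary distributions of a quadratic, energy conserving chain of shells forced only at the largest scale. We do not compute the exact exponents for $p>3$, and we leave open whether they are anomalous when $\delta=1$.

\section{Pathwise solutions}\label{sect:pathwise}

We first introduce notation that is used in the whole paper. Let $\bar u_j=\bar u_0k_j^{-1/3}$ for $j$ even and $\bar u_j=\delta\bar u_0k_j^{-1/3}$ for $j$ odd, where $\bar u_0^{-3}=\delta^2(\alpha\lambda^{-1/3}+\beta\lambda^{-2/3})$. The numbers $a:=\alpha_j\bar u_j^2\bar u_{j+1}$ and $b:=\beta_j\bar u_j\bar u_{j+1}^2$ do not depend on $j$, and
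\[
a+b=1,\qquad b=\frac{\beta}{\lambda^{1/3}\alpha+\beta},\qquad\theta:=\frac12-b\ge0 .
\]
We set
\[
v_j=u_j/\bar u_j,\qquad m_j=\bar u_j^2,\qquad d_j=\nu k_j^2m_j,\qquad\mu=\lambda^{2/3},\qquad\tau_j=k_j^{-2/3}=\mu^{-j},
\]
so that $m_j\asymp\tau_j$. With $\omega_j=av_j+bv_{j+1}$, the energy flux and the momentum flux are
\[
\Pi_j:=u_ju_{j+1}(\alpha_ju_j+\beta_ju_{j+1})=v_jv_{j+1}\omega_j,\qquad J_j:=v_j\omega_j+\tfrac12v_{j+1}^2 .
\]
Since $(v_j-v_{j+1})\omega_j=\frac12(v_j^2-v_{j+1}^2)+\theta(v_j-v_{j+1})^2$, the equations with $j\ge1$ read
\begin{equation}\label{eq:v}
m_j\dot v_j=v_{j-1}\omega_{j-1}-v_{j+1}\omega_j-d_jv_j=J_{j-1}-J_j+\theta(v_j-v_{j+1})^2-d_jv_j .
\end{equation}
From $0\le b\le\frac12\le a$ we get
\begin{equation}\label{J:positive}
\tfrac14\left(v_j^2+v_{j+1}^2\right)\le J_j\le v_j^2+v_{j+1}^2 .
\end{equation}
We write $\|\cdot\|$ for the $\ell^2$-norm, and we measure tails by
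\[
R_n:=\Big(\sum_{j\ge n}u_j^2\Big)^{1/2},\qquad V_n:=k_n^{1/3}R_n .
\]
Unless stated otherwise, $C$ and $\kappa$ denote positive constants that depend only on $\alpha,\beta,\delta,\lambda$ and on the order of the moment under consideration. In particular, $|v_n|\le CV_n$.

In the rest of this section $\nu=0$ and $\beta<\lambda^{1/3}\alpha$, that is, $\theta>0$.

\begin{definition}[Admissible solution]\label{def:admissible}
Let $u_j\in C([0,\infty),\mathbb R)$, $j\ge0$, satisfy \eqref{eq:v} for $j\ge1$. A time $s$ is \emph{good} if $\|u(s)\|<\infty$ and
\begin{equation}\label{energy:ineq}
R_{n+1}^2(t)\le R_{n+1}^2(s)+2\int_s^t\Pi_n\qquad\mbox{for all }t\ge s,\ n\ge0 .
\end{equation}
We call $u$ \emph{admissible} if $s=0$ and almost every $s>0$ are good and if, for every $T$,
\begin{equation}\label{admissible}
\liminf_{n\to\infty}\int_0^TV_n^3<\infty,\qquad\sum_j\int_0^T(v_j-v_{j+1})^2<\infty .
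\end{equation}
\end{definition}

We will see that inviscid limits of stationary solutions are almost surely admissible. Uniqueness of admissible solutions is never used.

\begin{remark}\label{rmk:good}
If an admissible $u$ is left-continuous in $\ell^2$ at $s$, then $s$ is good: let good times increase to $s$ in \eqref{energy:ineq}. Moreover, $|\Pi_n|\le R_{n+1}|u_n|(\alpha_n|u_n|+\beta_nR_{n+1})$. Hence, by comparison, for $s$ good and $t\ge s$,
\begin{equation}\label{tail}
R_{n+1}(t)\le R_{n+1}(s)+\int_s^t|u_n|\left(\alpha_n|u_n|+\beta_nR_{n+1}\right).
\end{equation}
\end{remark}

\subsection{Relative energy}\label{subsect:relative}

The Kolmogorov equilibria are the constant sequences $v_j=\bar v>0$. Given $\bar v$, we put
\[
z_j:=v_j-\bar v,\qquad H_n(t;\bar v):=\frac12\sum_{j>n}m_jz_j^2(t),\qquad Q_n:=\Pi_n-\bar vJ_n+\tfrac12\bar v^3 .
\]
Expanding the products gives
\begin{equation}\label{Q}
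Q_n=\bar v\left[(1+a)z_nz_{n+1}-\theta z_{n+1}^2\right]+z_nz_{n+1}(az_n+bz_{n+1}).
\end{equation}

\begin{theorem}[Relative energy inequality]\label{thm:relative}
Let $u$ be admissible. For every $n\ge0$ and $\bar v>0$, in the sense of distributions on $(0,\infty)$,
\begin{equation}\label{relative}
\frac{d}{dt}H_n+\theta\bar v\sum_{j>n}(v_j-v_{j+1})^2\le Q_n .
\end{equation}
\end{theorem}

The point is to show that momentum cannot escape to $j=\infty$ unless enough energy is dissipated there.

\begin{proof}
Let $E_n=\frac12R_{n+1}^2$. By \eqref{energy:ineq}, $\mathcal D:=\Pi_n-\frac{d}{dt}E_n$ is a nonnegative measure. By \eqref{eq:v} it does not depend on $n$. Fix a test function $\varphi\ge0$ supported in $(0,T)$. Let $N\to\infty$ along a sequence on which $\int_0^TV_{N-1}^3\le K$, for some finite $K$. Summing \eqref{eq:v}, we get
\[
\frac{d}{dt}\sum_{n<j\le N}m_jv_j=J_n-J_N+\theta\sum_{n<j\le N}(v_j-v_{j+1})^2 .
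\]
The remainder $\sum_{j>N}m_j|v_j|\le C\tau_NV_{N-1}$ tends to zero in $L^1(0,T)$. Up to a constant, $H_n$ equals $E_n-\bar v\sum_{j>n}m_jv_j$. It is therefore enough to prove that
\begin{equation}\label{boundary}
\bar v\,\limsup_N\int\varphi J_N\le\int\varphi\,d\mathcal D+\tfrac12\bar v^3\int\varphi .
\end{equation}
The functions $v_{N-1},v_N,v_{N+1}$ are bounded in $L^3(0,T)$, and their differences tend to zero in $L^2(0,T)$. Hence $J_N-\frac32v_N^2\to0$ and, by \eqref{eq:v}, $\tau_N\dot v_N\to0$ in $L^1(0,T)$.

Fix $\Lambda>1$. Choose $\Theta\in C_c^1(\mathbb R)$ with $|\Theta|\le1$, $v\Theta(v)\ge0$, and $\Theta(v)=\operatorname{sgn}v$ for $\Lambda^{-1}\le|v|\le\Lambda$. Choose $F\in C^1([0,\infty))$ such that $F'$ has compact support, $0\le F'\le1$, and $F'=1$ on $[0,\Lambda^2]$. Write $F_N=F(E_N/\tau_N)$ and $F_N'=F'(E_N/\tau_N)$. Mollifying $E_N$ in time, we find
\[
\Big|\frac{d}{dt}(\tau_NF_N)-F_N'\Pi_N\Big|\le\mathcal D
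\]
as measures. Testing with $\varphi\,\Theta(v_N)$ yields
\[
\int\varphi\,d\mathcal D\ge\int\varphi\,\Theta(v_N)F_N'\Pi_N+\int\tau_NF_N\left[\varphi'\,\Theta(v_N)+\varphi\,\Theta'(v_N)\dot v_N\right].
\]
The last integral tends to zero. Where $\Theta(v_N)F_N'\ne0$, both $v_N$ and $v_{N+1}$ are bounded uniformly in $N$. So we may replace $\Pi_N$ by $v_N^3$, with an error that vanishes in the limit.

Let $A_N=\{t\le T:|v_N|\le\Lambda,\ E_N\le\Lambda^2\tau_N\}$. Since $|v|^3+\frac12\bar v^3\ge\frac32\bar vv^2$ for all real $v$,
\[
\Theta(v_N)F_N'v_N^3\ge\tfrac32\bar v\,v_N^2\mathbf 1_{A_N}-\tfrac12\bar v^3-\Lambda^{-3}.
\]
Outside $A_N$ we have $V_{N-1}\ge\kappa\Lambda$, so the integral of $v_N^2$ over $[0,T]\setminus A_N$ is at most $CK/\Lambda$. Letting $N\to\infty$ and then $\Lambda\to\infty$, we obtain \eqref{boundary}.
\end{proof}

The function $H_n$ is lower semicontinuous in time. Thus \eqref{relative}, with or without an integrating factor, can be integrated from almost every $s$ to \emph{every} $t>s$. It follows that one shell controls all the subsequent ones, whatever their initial size.

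\begin{corollary}[Relaxation]\label{cor:relaxation}
Let $u$ be admissible and $\bar v\in[\frac12,2]$. Suppose that $|v_n-\bar v|\le\eps\le\theta/4$ on $[t_1,t_2]$, and let $H^*=\limsup_{s\downarrow t_1}H_n(s;\bar v)$. Then, for $t\in(t_1,t_2]$ and $j>n$,
\[
H_n(t;\bar v)\le H^*e^{-\kappa(t-t_1)/\tau_n}+C\eps^2\tau_n,\qquad\int_{t_1}^{t_2}z_j^2\le C(j-n)\left[H^*+\eps^2(t_2-t_1)\right].
\]
\end{corollary}

\begin{proof}
By \eqref{Q}, $Q_n\le C\eps^2-\frac\theta4z_{n+1}^2$. Hence $\frac{d}{dt}H_n+\frac\theta4\mathcal G\le C\eps^2$, where $\mathcal G=z_{n+1}^2+\sum_{j>n}(z_j-z_{j+1})^2$. By the Cauchy--Schwarz inequality, $z_j^2\le(j-n)\mathcal G$, and so $H_n\le C\tau_n\mathcal G$. Both estimates follow by integration.
\end{proof}

\subsection{Regularity}\label{subsect:regularity}

Given an integer $L$ and a constant $C_0\ge1$, let $I_n(t)=[t-L^2\tau_n,t]$. For $t\ge L^2\tau_n$ we define the distance from equilibrium at scale $n$ by
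\[
X_n(t):=\inf_{\bar v>0}\Big\{|\bar v-1|+2C_0\sup_{s\in I_n(t)}\left(H_n(s;\bar v)/\tau_n\right)^{1/2}\Big\}.
\]

\begin{theorem}[Regularity]\label{thm:regularity}
There exist $L$, $C_0$, $M\ge1$ and $\eta>0$ such that, if $u$ is admissible and $X_n(t)<\eta$, then:
\begin{itemize}
\item[i)] $X_{n+L}(t)\le X_n(t)$;
\item[ii)] $R_j(t)\le Mk_j^{-1/3}$ for all $j>n$, and $t$ is a good time;
\item[iii)] for every $t'>t$,
\[
X_n(t')\le X_n(t)+C\Big(\frac1{\tau_n}\int_t^{t'}\left(1+|v_n|+|v_{n+1}|\right)^3\Big)^{1/2}.
\]
\end{itemize}
\end{theorem}

The proof follows the excess decay scheme of elliptic regularity theory, and it rests on the next lemma. The geometric weight used there is a variant of the one in the uniqueness proofs of \cite{BaFlMo10,ABCFP14}.

\begin{lemma}\label{lmm:decay}
There exist $L$, $C_0\ge1$ and $\eps_0>0$ with the following property. Let $u$ be admissible, $|\bar v-1|\le\frac14$ and $0<\eps\le\eps_0$. If $H_n(\cdot;\bar v)\le\eps^2\tau_n$ on $I_n(t)$, then there is $\bar v'>0$ such that
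\[
|\bar v'-\bar v|\le C_0\eps\qquad\mbox{and}\qquad H_{n+L}(\cdot;\bar v')\le\tfrac14\eps^2\tau_{n+L}\ \mbox{ on }I_{n+L}(t).
\]
\end{lemma}

\begin{proof}
We shift the indices and the time, and we take $\tau_n$ as the unit of time. This preserves \eqref{eq:v} and the bounds $m_j\asymp\mu^{-j}$, so we may assume $n=0$ and $I_n(t)=[-L^2,0]$. We will choose $L$ large, then an integer $N\ge L$, and then $\eps_0$. The constants $C,\kappa$ do not depend on these choices.

By hypothesis, $|z_j|\le C\eps\mu^{j/2}$ on $[-L^2,0]$ for $j\ge1$. Equation \eqref{eq:v} and Corollary~\ref{cor:relaxation} at the shell $1$ then give
\begin{equation}\label{ends}
|\dot v_2|\le C\eps,\qquad\int_{-L^2}^0z_{N+1}^2\le CNL^2\eps^2 .
\end{equation}
Let $0<\Delta\le\Delta_*:=2L^2\mu^{-L}\le1$, and set $y_j(s)=v_j(s)-v_j(s-\Delta)$ for $s\in[1-L^2,0]$. For $3\le j\le N$,
\[
m_j\dot y_j=\bar v\left[(1+a)y_{j-1}-(a-b)y_j-(1+b)y_{j+1}\right]+O(\eps\mu^{N/2})\left(|y_{j-1}|+|y_j|+|y_{j+1}|\right).
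\]
Since $a>b$, we can fix $\gamma<1$ larger than both $\mu^{-1}$ and $(1+b)/(1+a)$. Then
\[
0<(1+a)\gamma^{1/2}-(1+b)\gamma^{-1/2}<a-b .
\]
Consider $Y=\frac12\sum_{j=3}^N\gamma^jm_jy_j^2$. In $\dot Y$, the interior off-diagonal terms of the linear part add up to
\[
\bar v\left[(1+a)\gamma-(1+b)\right]\sum_{j=3}^{N-1}\gamma^jy_jy_{j+1}\le\bar v\left[(1+a)\gamma^{1/2}-(1+b)\gamma^{-1/2}\right]\sum_{j=3}^N\gamma^jy_j^2 .
\]
They are therefore strictly dominated by the diagonal terms. If $\eps_0\mu^{N/2}$ is small enough, Young's inequality gives
\[
\dot Y\le-\kappa Y+C\left(y_2^2+\gamma^Ny_{N+1}^2\right).
\]
Moreover, $Y(1-L^2)\le4\eps^2$. Choose $N$ so that $N\gamma^N\le\mu^{-2L}$. By \eqref{ends},
\[
Y(0)\le C\eps^2\left(e^{-\kappa L^2}+\Delta_*^2+NL^2\gamma^N\right)\le C\eps^2L^4\mu^{-2L}.
\]
Hence $y_L^2(0)\le C\eps^2L^4(\gamma\mu)^{-L}$ for every $\Delta\le\Delta_*$. With $\bar v':=v_L(0)$, this says that
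\[
|v_L-\bar v'|^2\le C\eps^2L^4(\gamma\mu)^{-L}\qquad\mbox{on }[-\Delta_*,0].
\]
We also have $|\bar v'-\bar v|\le C\mu^{L/2}\eps=:C_0\eps$, and therefore $H_L(\cdot;\bar v')\le C\eps^2$ on $[-L^2,0]$. For small $\eps_0$, Corollary~\ref{cor:relaxation} applies at the shell $L$ on $[-\Delta_*,0]$. On the second half of this interval, which is $I_L(0)$, it gives
\[
H_L(\cdot;\bar v')\le C\eps^2\left(\mu^Le^{-\kappa L^2}+L^4(\gamma\mu)^{-L}\right)\mu^{-L}.
\]
Since $\gamma\mu>1$, the right-hand side is at most $\frac14\eps^2\mu^{-L}$ when $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Take $L,C_0$ from Lemma~\ref{lmm:decay} and $\eta=\min\{\frac14,\eps_0\}$. In the notation of the lemma, $|\bar v'-1|+2C_0\frac\eps2\le|\bar v-1|+2C_0\eps$. This proves i).

By iteration, $X_{n+iL}(t)<\eta$ for all $i\ge0$. Hence $R_{n+iL+1}^2\le C\tau_{n+iL}$ on $I_{n+iL}(t)$. As $R_j$ is nonincreasing in $j$, the bound in ii) follows. The same estimate shows that $u$ is left-continuous in $\ell^2$ at $t$, so $t$ is good by Remark~\ref{rmk:good}.

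Finally, we integrate \eqref{relative} from times that increase to $t$. We get $H_n\le\sup_{I_n(t)}H_n+\int_t^{t'}|Q_n|$ on $I_n(t')$, which implies iii).
\end{proof}

\subsection{Pulses}\label{subsect:pulses}

We now follow a strong excitation of the first shell through a quiet background.

\begin{theorem}[Propagation of pulses]\label{thm:pulse}
Let $0<\beta<\lambda^{1/3}\alpha$ and let $h$ satisfy \eqref{def:h}. There exists $\delta_0>0$ such that, for each $\delta\le\delta_0$, there is $U\ge1$ with the following property. Let $u$ be admissible, with $X_0(t_0)\le\eta/2$ and $u_0(t_0)\ge U$. Suppose that
\[
f_0(t):=u_0(t)-u_0(t_0)+\int_{t_0}^tu_1(\alpha_0u_0+\beta_0u_1)
\]
satisfies $|f_0|\le1$ on $[t_0,t_0+1]$. Then, for every $p\ge1$ and every even $j$,
\begin{equation}\label{occupation}
\int_{t_0}^{t_0+1}|u_j|^p\ge\kappa\,k_j^{-1-(p-1)h}.
\end{equation}
\end{theorem}

Write $x_n=u_{2n}$, $w_n=u_{2n+1}$, $A=\beta$ and $B=\lambda\alpha>A$. Apart from the equation for $x_0$, the system is
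\begin{equation}\label{toda}
\left\{\begin{array}{l}
\dot x_n=k_{2n-2}\,w_{n-1}(Bw_{n-1}+\delta\lambda\beta x_n)-k_{2n}\,w_n(Aw_n+\delta\alpha x_n)\\[3pt]
\dot w_n=k_{2n}\left[(Ax_n-Bx_{n+1})w_n+\delta\left(\alpha x_n^2-\lambda\beta x_{n+1}^2\right)\right].
\end{array}\right.
\end{equation}
For $\delta=0$ this is a Toda lattice with unequal masses, written in Flaschka's variables \cite{Fla74}. The pulse is a sequence of elastic collisions, each with a lighter particle. Every collision starts when the term $\delta\alpha x_n^2$ seeds an exponential growth of $w_n$. This way of delaying a transfer appears in \cite{Tao16,ChDaPa26}. We set
\[
\Gamma=\sqrt{A^2+B^2},\qquad\rho=\frac{2AB}{\Gamma^2}=\lambda^{-2h_0},\qquad\chi=\frac{B^2-A^2}{\Gamma^2}>0,
\]
and we note that $A-B\rho=-A\chi$.

We will choose a small $\eps$, then a small $\delta$, and then a large $U$. In this subsection $C$, $\kappa$ and $O(\cdot)$ do not depend on these three parameters, nor on the shell. A dependence on $\eps$ or $\delta$ is shown by a subscript. The constants $L,M,\eta$ do depend on $\delta$.

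We first describe one collision, in units in which $t_0=0$ and $x_0(0)=1$.

\begin{lemma}\label{lmm:collision}
Suppose that $0$ is a good time and that, for some $I\ge3$,
\[
x_0(0)=1,\qquad w_0(0)\ge-\delta^{5/4},\qquad R_i(0)\le\delta^{(2i+1)/4}\quad\mbox{for }1\le i\le I .
\]
Let $T_1$ and $T_2$ be the first and the second time at which $w_0=\eps$. Let $T$ be the minimum of $T_2$ and of the first time at which $|f_0|=\eps^{3/2}$. Then $T\le C|\log\delta|$ and, on $[0,T]$,
\begin{equation}\label{during}
\chi-C\eps^{3/2}\le x_0\le2,\qquad R_i\le\tfrac\rho2\,\delta^{(2i-3)/4}\quad\mbox{for }3\le i\le I .
\end{equation}
If $T=T_2$, then also
\begin{equation}\label{after}
T\ge\kappa,\qquad|x_0(T)-\chi|+|x_1(T)-\rho|\le C\eps^{3/2},\qquad w_1(T)\ge-\tfrac\rho2\,\delta^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
We work on the largest interval $[0,T']\subset[0,T]$ on which $|x_0|,|w_0|,|x_1|\le2$ and $|w_1|\le\delta^{3/4}$. These bounds will be improved, so that $T'=T$. With $\tilde x=x_0-f_0$, we have
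\begin{equation}\label{reduced}
\dot{\tilde x}=-Aw_0^2+O(\delta),\qquad\dot x_1=Bw_0^2+O(\delta).
\end{equation}

Consider first $t\le T_1$. As long as $|x_0-1|+|x_1|\le\eps$, the second equation in \eqref{toda} and the bound $w_0(0)\ge-\delta^{5/4}$ give $\dot w_0\ge\kappa(|w_0|+\delta)$. Hence $t\le C|\log\delta|$ and $\int_0^tw_0^2\le C(w_0^2(t)+\delta)$. By \eqref{reduced},
\[
|\tilde x-1|+|x_1|\le C\left(w_0^2+\delta|\log\delta|\right)\le C\eps^2 .
\]
So the condition $|x_0-1|+|x_1|\le\eps$ persists. The same estimates bound the integral of $|x_1|$ over this phase by $C$. Since $\dot w_0(T_1)>0$, we have $w_0\ge\eps$ between $T_1$ and $T_2$.

For $t\ge T_1$, let $\xi=(A\tilde x-Bx_1)/\Gamma$ and $\xi^\perp=(B\tilde x+Ax_1)/\Gamma$. Then
\[
\dot\xi=-\Gamma w_0^2+O(\delta),\qquad\dot\xi^\perp=O(\delta),\qquad\dot w_0=(\Gamma\xi+Af_0)w_0+O(\delta).
\]
The function $\xi$ is bounded and $\dot\xi\le-\frac\Gamma2w_0^2$. Thus $\int w_0^2\le C$, and this phase lasts at most $C\eps^{-2}\le C|\log\delta|$. Since $\frac{d}{dt}(\xi^2+w_0^2)=2Af_0w_0^2+O(\delta)$, we obtain
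\[
\xi^2+w_0^2=\frac{A^2}{\Gamma^2}+O(\eps^{3/2}),\qquad\xi^\perp=\frac B\Gamma+O(\eps^{3/2}).
\]
In particular, $x_0^2+w_0^2+x_1^2=1+O(\eps^{3/2})$. The first part of \eqref{during} follows from
\[
\tilde x=\frac{A\xi+B\xi^\perp}\Gamma,\qquad x_1=\frac{A\xi^\perp-B\xi}\Gamma .
\]
If the time $T_2$ is reached, then $w_0=\eps$ and $\dot w_0\le0$ there, which forces $\xi=-A/\Gamma+O(\eps^{3/2})$. This gives the values of $x_0$ and $x_1$ in \eqref{after}. It also gives $T_2\ge\kappa$, because $|\dot x_1|\le C$.

We turn to the tails. Over the two phases, $\int|x_1|\le C\eps^{-2}$. By \eqref{tail},
\[
R_3(t)\le\delta^{7/4}+\lambda^2\int_0^t|x_1|\left(\delta\alpha|x_1|+\beta R_3\right),
\]
and Gronwall's lemma yields $R_3\le C_\eps\delta$. Since $|w_1|\le R_3$, we conclude that $T'=T$. We also get \eqref{during} for $i=3$. If \eqref{during} holds for some $i$ with $3\le i<I$, then \eqref{tail} gives
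\[
R_{i+1}\le\delta^{(2i+3)/4}+C|\log\delta|\,\lambda^i\delta^{(2i-3)/2}\le\delta^{(2i-1)/4}\left[\delta+C|\log\delta|\,(\lambda\delta^{1/12})^i\right].
\]
Here we used $(2i-5)/4\ge i/12$. For small $\delta$ the bracket is at most $\rho/2$, uniformly in $i\ge3$, so \eqref{during} follows by induction.

Finally, $|x_2|\le R_3\le C_\eps\delta$, and so $\int_0^T|Ax_1-Bx_2|\le C_\eps$. We solve the linear equation for $w_1$ in \eqref{toda} and discard the positive source $\delta\alpha x_1^2$. We get $w_1(T)\ge-C_\eps(\delta^{7/4}+\delta^3|\log\delta|)$, which completes the proof of \eqref{after}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pulse}]
Take $\eps$ so small that $\rho-\eps\ge\max\{\lambda^{-2h},\rho/2\}$. We construct times $t_0<t_1<\dots$ such that, with $U_n:=x_n(t_n)$,
\begin{equation}\label{steps}
\Big|\frac{U_{n+1}}{U_n}-\rho\Big|\le\eps,\qquad\kappa\le k_{2n}U_n(t_{n+1}-t_n)\le C|\log\delta|,\qquad x_n\ge\frac\chi2U_n\ \mbox{ on }[t_n,t_{n+1}].
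\end{equation}
Then $U_n\ge Uk_{2n}^{-h}$ and $k_{2n}U_n$ grows geometrically. Hence $t_n-t_0\le C|\log\delta|/U<1$, and \eqref{occupation} follows.

\smallskip
\emph{The induction.} The ratio between the pulse and the Kolmogorov amplitude is $G_n:=k_{2n}^{1/3}U_n$. By \eqref{steps}, it is multiplied at each step by at least $\lambda^{2/3-2h}>1$, and $G_0\ge U$. Let $q=\delta^{1/2}\lambda^{1/3}$, which we may assume to be at most $\mu^{-2}$. Define
\[
P_n(j):=U_n\,\delta^{(2(j-2n)+1)/4},\qquad\mbox{so that}\qquad k_j^{1/3}P_n(j)=\delta^{1/4}G_n\,q^{\,j-2n}.
\]
Let $l_n$ be the largest multiple of $L$ such that $k_{l_n}^{1/3}P_n(l_n)\ge M$. This shell separates the pulse from the quiet background. The sequence $l_n$ is nondecreasing and, for $U$ large,
\begin{equation}\label{ln}
l_n\ge2n+3,\qquad\mu^{l_n-2n}\le G_n^{1/2},\qquad k_{l_n}^{1/3}P_n(l_n)\le Mq^{-L}.
\end{equation}
Together with \eqref{steps} for the previous steps, we prove by induction that:
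\begin{itemize}
\item[a)] $w_n(t_n)\ge-\delta^{5/4}U_n$, and $R_j(t_n)\le P_n(j)$ for $2n<j\le l_n$;
\item[b)] $X_{l_n}(t_n)\le\eta/2+C_\delta\sum_{i<n}G_i^{-1/4}$;
\item[c)] for each $i<n$, $|x_i-\chi U_i|<\eps U_i$ on $[t_{i+1},t_n]$.
\end{itemize}
We take $U$ so large that the right-hand side in b) is always smaller than $\eta$. For $n=0$, a) and b) follow from Theorem~\ref{thm:regularity}, provided $\delta^{5/4}U\ge M$, while c) is empty.

Assume a)--c) at step $n$. By b), $t_n$ is a good time. For $1\le i\le n$, the input that $x_i$ receives from behind is
\[
f_i(t):=k_{2i-2}\int_{t_i}^tw_{i-1}(Bw_{i-1}+\delta\lambda\beta x_i).
\]
The equations and \eqref{tail} are invariant under the change $u_j(t)\mapsto U_n^{-1}u_{2n+j}\big(t_n+t/(k_{2n}U_n)\big)$. So Lemma~\ref{lmm:collision} applies, with $I=l_n-2n$ and with $f_n/U_n$ in place of $f_0$. Let $t^*$ be the time that corresponds to $T$, or the first time at which one of the inequalities in c) fails, whichever comes first. As above, $t^*<t_0+1$.

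\smallskip
\emph{Behind the pulse.} Let $i<n$. By c), and by \eqref{during} at step $i+1$, on $[t_{i+1},t^*]$ we have
\[
|x_i-\chi U_i|\le\eps U_i,\qquad(\chi-\eps)U_{i+1}\le x_{i+1}\le2U_{i+1}.
\]
Therefore $Ax_i-Bx_{i+1}\le(-A\chi^2+C\eps)U_i\le-\kappa U_i$. Since $w_i(t_{i+1})=\eps U_i$, equation \eqref{toda} gives
\[
|w_i(t)|\le CU_i\left(\eps\,e^{-\kappa k_{2i}U_i(t-t_{i+1})}+\delta\right).
\]
Moreover, $k_{2i}U_i(t^*-t_{i+1})\le C|\log\delta|$. Hence
\begin{equation}\label{wake}
k_{2i}\int_{t_{i+1}}^{t^*}|w_i|\left(|w_i|+\delta U_i\right)\le C\left(\eps^2+\delta^2|\log\delta|\right)U_i\le C\eps^2U_i .
\end{equation}
It follows that $|f_i|\le C\eps^2U_i$ on $[t_i,t^*]$ for $1\le i\le n$. The same holds for $i=0$ if $U\ge\eps^{-2}$. We insert these bounds and \eqref{wake} in the equation for $x_i$, and we use \eqref{after} at step $i$. We get $|x_i-\chi U_i|\le C\eps^{3/2}U_i$ on $[t_{i+1},t^*]$ for all $i<n$.

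Thus c) does not fail at $t^*$, and $|f_n(t^*)|<\eps^{3/2}U_n$. So $t^*$ corresponds to $T_2$, and we set $t_{n+1}:=t^*$. Lemma~\ref{lmm:collision} now gives \eqref{steps} and the lower bound on $w_{n+1}(t_{n+1})$. We have also proved c) at step $n+1$.

\smallskip
\emph{Ahead of the pulse.} By \eqref{during}, $R_{l_n}\le P_n(l_n)/\delta$ on $[t_n,t_{n+1}]$. By \eqref{ln}, this gives $|v_{l_n}|+|v_{l_n+1}|\le C_\delta$ on that interval. Its length satisfies
\[
\frac{t_{n+1}-t_n}{\tau_{l_n}}\le C|\log\delta|\,\frac{\mu^{l_n-2n}}{G_n}\le C_\delta G_n^{-1/2}.
\]
These constants depend neither on $n$ nor on $U$. Part iii) of Theorem~\ref{thm:regularity} yields
\[
X_{l_n}(t_{n+1})\le X_{l_n}(t_n)+C_\delta G_n^{-1/4}<\eta .
\]
Part i) of that theorem then gives b) at step $n+1$. Part ii) gives $R_j(t_{n+1})\le Mk_j^{-1/3}\le P_{n+1}(j)$ for $l_n<j\le l_{n+1}$. For $2n+2<j\le l_n$, the bound $R_j(t_{n+1})\le P_{n+1}(j)$ follows from \eqref{during}, because $U_{n+1}\ge\frac\rho2U_n$. This proves a) and closes the induction.
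\end{proof}

\section{Stationary solutions}\label{sect:stationary}

Let $\nu>0$. The nonlinearity of \eqref{model} is $\mathcal B(u,u)$, where
\[
\mathcal B(u,u')_j=u'_{j-1}(\alpha_{j-1}u_{j-1}+\beta_{j-1}u_j)-u'_{j+1}(\alpha_ju_j+\beta_ju_{j+1}).
\]
The operator $\mathcal B(u,\cdot)$ is skew-symmetric, and $\|\mathcal B(u,u')\|^2\le C\|u\|^2\sum_jk_j^2(u_j')^2$. The following facts are standard for such systems; see \cite{ChMi10,FrGHVi16}. The equation is globally well posed in $\ell^2$, and
\begin{equation}\label{ito}
d\|u\|^2=(\sigma^2-2D)\,dt+2\sigma u_0\,dW,\qquad D:=\nu\sum_jk_j^2u_j^2=\sum_jd_jv_j^2 .
\end{equation}
Stationary solutions exist, by the Krylov--Bogoliubov argument. Since $D\ge\nu\|u\|^2$, each of them satisfies $\E[(1+\|u\|)^q(1+D)]<\infty$ for all $q$, and $\E D=\sigma^2/2$. Our results apply to all stationary solutions, so their uniqueness is not needed.

The change $u(t)\mapsto\sigma^{-2/3}u(\sigma^{-2/3}t)$ replaces $(\sigma,\nu)$ by $(1,\nu\sigma^{-2/3})$. We therefore take $\sigma=1$ in all the proofs.

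\subsection{Kolmogorov scaling}\label{subsect:K41}

Let $k_\nu:=\sigma^{1/2}\nu^{-3/4}$ be the Kolmogorov wave number.

\begin{theorem}[Kolmogorov scaling]\label{thm:K41}
For all parameters in \eqref{coefficients}, all $\nu,\sigma>0$ and all $p>0$, every stationary solution of \eqref{model} satisfies:
\begin{itemize}
\item[i)] $S_p(j)\le C\sigma^{2p/3}k_j^{-\min\{p/3,1\}}$ for all $j$;
\item[ii)] $\left|\E\Pi_j-\sigma^2/2\right|\le C\sigma^2(k_j/k_\nu)^{4/3}$ for all $j$;
\item[iii)] $S_p(j)\ge\kappa\,\sigma^{2p/3}k_j^{-p/3}$ whenever $k_j\le\kappa k_\nu$.
\end{itemize}
In particular, the mean energy stays bounded as $\nu\to0$, while the mean dissipation rate equals $\sigma^2/2$.
\end{theorem}

The second moment bound in \cite{FrGHVi16} comes from averaging the equations for the single components. Here we sum those equations against a random weight, which turns the quadratic flux $J_n$ into a cubic quantity. The weight is cut off at a dissipation scale that depends on the solution.

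\begin{proof}
Fix $q\ge0$. Let $\mathcal E=1+\|u\|^2$ and $G=\mathcal E^{q/2}$, and write $\langle F\rangle=\E[GF]/\E G$. It\^o's formula for $\mathcal E^{q/2+1}$ and stationarity give $\langle D\rangle\le C$. Define
\[
S:=\sup_n\,\langle|v_n|^3\rangle .
\]
This is finite, because $|v_n|^3\le C\|u\|^2(D/\nu)^{1/2}$. By Minkowski's inequality, $\langle V_n^3\rangle\le CS$ for every $n$. We claim that $S\le C$.

Fix $n\ge0$ and a large integer $N$, on which the constants will not depend. Let $l=\max\{n-N,0\}$ and $r_j=\nu k_j^{4/3}\asymp d_j$. Set
\[
Z=\left(1+R_l^2/\tau_n\right)^{1/2},\qquad\psi_j(Z)=\frac{Z^2}{Z+r_j},\qquad\Phi=\sum_{j>n}m_jv_j\,\psi_j(Z).
\]
We will use the elementary bounds
\[
V_n\le Z\le1+\lambda^{N/3}V_l,\qquad\sum_{j>n}m_j|v_j|\le C\tau_nV_n,\qquad\sum_jr_j\psi_j^2\le CZ^3,
\]
\[
Z-r_j\le\psi_j\le Z,\qquad0\le\psi_j-\psi_{j+1}\le r_{j+1},\qquad0\le\psi_j'\le1,\qquad0\le\psi_j''\le2/Z .
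\]
We apply It\^o's formula to $G\Phi$. For fixed $\nu$ and $n$ all the series converge and all the terms are integrable, thanks to $\psi_j\le Z^2/r_j$ and to the moment bounds recalled above. The drift of $\Phi$ has two parts.

The first part comes from the $v_j$. By \eqref{eq:v}, $\theta\ge0$ and a summation by parts, it is at least
\[
\psi_{n+1}J_n-\sum_{j>n}(\psi_j-\psi_{j+1})J_j-\sum_{j>n}d_j|v_j|\psi_j\ \ge\ ZJ_n-CD-CZ^{3/2}D^{1/2}.
\]
Here we used $\sum_jr_{j+1}J_j\le CD$ and the Cauchy--Schwarz inequality. By \eqref{J:positive}, $ZJ_n\ge\kappa|v_n|^3$.

The second part comes from $Z$. If $l\ge1$, then $\tau_nZ\dot Z=\Pi_{l-1}-\sum_{j\ge l}d_jv_j^2$. If $l=0$, we use \eqref{ito} and $u_0^2\le\tau_nZ^2$. In both cases the drift of $\psi_j(Z)$ is bounded in modulus by $C(1+D+|\Pi_{l-1}|)/(\tau_nZ)$, with the convention $\Pi_{-1}=V_{-1}=0$. For $l\ge1$ we have $|v_l|\le C\lambda^{-N/3}Z$, and so $|\Pi_{l-1}|\le C\lambda^{-N/3}ZV_{l-1}^2$. The second part is therefore bounded in modulus by
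\[
C\,\frac{V_n}{Z}\left(1+D+|\Pi_{l-1}|\right)\le C(1+D)+C\lambda^{-N/3}V_nV_{l-1}^2 .
\]

We are left with the terms that come from $G$. We have $|\Phi|\le C\tau_nZ^2\le C\mathcal E$, and the drift of $G$ is bounded in modulus by $CG(1+D)/\mathcal E$. The covariation of $G$ and $\Phi$ vanishes unless $l=0$. In that case its density is at most $CG\,u_0^2V_n/(\mathcal EZ)\le CG$ in modulus.

By stationarity, the drift of $G\Phi$ has mean zero. Collecting the estimates, using H\"older's inequality and taking the supremum over $n$, we obtain
\[
S\le C+C\left(1+\lambda^NS\right)^{1/2}+C\lambda^{-N/3}S .
\]
We fix $N$ so that $C\lambda^{-N/3}\le\frac12$, and the claim follows.

In particular, $\langle\|u\|^3\rangle\le C$, and so $\E\,\mathcal E^{(q+3)/2}\le C\,\E\,\mathcal E^{q/2}$. By H\"older's inequality this implies $\E G\le C$. Therefore
\[
\E|u_n|^{q+3}\le\E\left[G|u_n|^3\right]\le Ck_n^{-1}.
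\]
This is i) for $p\ge3$. The case $p<3$ follows from Jensen's inequality.

The energy balance of the first $j+1$ shells reads $\E\Pi_j=\frac12-\sum_{i\le j}d_i\E v_i^2$. By i), the sum is at most $Cr_j=C(k_j/k_\nu)^{4/3}$. This proves ii).

Suppose now that $r_j$ is small, so that $r_0$ is small too. By ii), \eqref{J:positive} and i) with $p=4$,
\[
\tfrac14\le\E\Pi_0\le C\,\E J_0^{3/2}\le C(\E J_0)^{1/2}(\E J_0^2)^{1/2}\le C(\E J_0)^{1/2}.
\]
Averaging \eqref{eq:v} and summing over the shells, we get
\begin{equation}\label{J:monotone}
\E J_j=\E J_0+\theta\sum_{i=1}^j\E(v_i-v_{i+1})^2-\sum_{i=1}^jd_i\,\E v_i\ \ge\ \kappa-Cr_j .
\end{equation}
This is iii) for $p=2$. For $p>2$ we use Jensen's inequality. For $p<2$ we use i) and the interpolation $S_2^{3-p}\le S_p\,S_3^{2-p}$.
\end{proof}

\subsection{Inviscid limit}\label{subsect:limit}

By Theorem~\ref{thm:K41}, the value and the drift of each component have moments of all orders, bounded uniformly in $\nu\le1$. So the laws of the stationary solutions are tight in $C([0,\infty),\mathbb R)^{\mathbb N}$.

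\begin{definition}[Inviscid stationary limit]
An \emph{inviscid stationary limit} is a limit in law $(u,W)$ of stationary solutions of \eqref{model} and of their driving noises, along a sequence $\nu\to0$ with the other parameters fixed.
\end{definition}

Such a process $u$ is stationary and solves \eqref{model} with $\nu=0$. The process $W$ is a Brownian motion for the filtration generated by $(u,W)$. All moments of finitely many components converge.

\begin{proposition}[Admissibility]\label{prop:limit}
Every inviscid stationary limit satisfies i) and iii) of Theorem~\ref{thm:K41}, and $\E\Pi_j=\sigma^2/2$, for all $j\ge0$. If $\beta<\lambda^{1/3}\alpha$, then its trajectories are almost surely admissible, and $\E u_j^2/\bar u_j^2$ converges to a positive limit as $j\to\infty$.
\end{proposition}

\begin{proof}
The first assertion follows from the convergence of moments. We have $\sup_n\E V_n^3<\infty$, so the first condition in \eqref{admissible} holds by Fatou's lemma. Let $\theta>0$. In the limit, \eqref{J:monotone} shows that $\sum_j\E(v_j-v_{j+1})^2<\infty$, which gives the second condition. It also shows that $\E J_j$ increases to a finite positive limit. Since $\E J_j-\frac32\E v_j^2\to0$, the last assertion follows.

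We are left with \eqref{energy:ineq}, which holds for $\nu>0$. By Skorokhod's theorem we may assume that each component converges almost surely, locally uniformly in time. Fix $s\ge0$. Since $\E R_N^2(s)\le C\tau_N$ uniformly in $\nu$, the variables $u(s)$ converge in $\ell^2$ in probability, hence almost surely along a subsequence. By Fatou's lemma on the left-hand side, \eqref{energy:ineq} passes to the limit for all $t\ge s$ at once. So each fixed $s$ is almost surely good, and Fubini's theorem completes the proof.
\end{proof}

\begin{corollary}[The dyadic model]
Let $\delta=\alpha=1$, $\beta=\nu=0$ and $\lambda=2^c$, with $c\in[1,3)$. The unique positive stationary distribution of \cite{ABCFP14} satisfies $S_p(j)\asymp\sigma^{2p/3}2^{-cjp/3}$ for $0<p\le3$ and all $j$. Moreover, $2^{2cj/3}\E u_j^2$ has a finite positive limit.
\end{corollary}

\begin{proof}
For $\beta=0$ the set $H_+=\{u\in\ell^2:u_j\ge0\mbox{ for }j\ge1\}$ is invariant. So we may choose the viscous stationary solutions in $H_+$, and any limit of them is a stationary solution in $L^2(\Omega,H_+)$. By \cite[Cor.~2.1 and Thm.~3.3]{ABCFP14}, solutions in $H_+$ are pathwise unique, and all stationary solutions in $L^2(\Omega,H_+)$ have the same distribution. We conclude by Proposition~\ref{prop:limit}.
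\end{proof}

\subsection{Anomalous scaling}\label{subsect:anomaly}

We can now prove the main result.

\begin{theorem}[Anomalous scaling]\label{thm:anomaly}
Let $0<\beta<\lambda^{1/3}\alpha$ and let $h$ satisfy \eqref{def:h}. There exists $\delta_0>0$ such that, for $0<\delta\le\delta_0$, every inviscid stationary limit of \eqref{model} satisfies
\[
\kappa\,\sigma^{2p/3}k_j^{-1-(p-1)h}\le S_p(j)\le C\sigma^{2p/3}k_j^{-1}\qquad\mbox{for all }p\ge3,\ j\ge0 .
\]
The constants depend only on $\alpha,\beta,\delta,\lambda,h$ and $p$. In particular,
\begin{equation}\label{flatness}
\frac{S_p(j)}{S_2(j)^{p/2}}\ge\kappa\,k_j^{\,p/3-1-(p-1)h},
\end{equation}
and this exponent is positive for $p>3(1-h)/(1-3h)$.
\end{theorem}

The noise first holds $u_0$ almost constant, until the whole chain is close to equilibrium. It then raises $u_0$ abruptly. This takes a bounded time, so its probability does not depend on the shell under observation.

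\begin{proof}
The upper bound is contained in Proposition~\ref{prop:limit}. For the lower bound, take $\delta_0$ and $U$ from Theorem~\ref{thm:pulse}. Since $\E\|u(0)\|^2\le C$, we can fix $K$, the same for all limits, such that $\Prob(\|u(0)\|\le K)\ge\frac12$.

Let $T\ge L^2+2$, $t_0\in(T,T+1]$ and $\eps_1\in(0,1)$ be constants to be chosen. Let $\phi$ be the piecewise linear function with values $u_0(0),\bar u_0,\bar u_0,U+1$ at the times $0,1,T,t_0$. Consider the events
\[
\Omega_1=\Big\{\|u(0)\|\le K,\ \sup_{[0,t_0]}|u_0-\phi|<\eps_1\Big\},\qquad\Omega_2=\Big\{\sup_{t\in[t_0,t_0+1]}|W(t)-W(t_0)|\le1\Big\}.
\]

We check the hypotheses of Theorem~\ref{thm:pulse} on $\Omega_1\cap\Omega_2$. By \eqref{tail} and Gronwall's lemma, $R_1\le C$ on $[0,2]$. Hence $H_0(\cdot;1)\le C$ there, with a constant independent of $T,t_0,\eps_1$. On $[1,T]$ we have $|v_0-1|\le\eps_1/\bar u_0$. For small $\eps_1$, Corollary~\ref{cor:relaxation} gives
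\[
H_0(t;1)\le Ce^{-\kappa(t-1)}+C\eps_1^2\qquad\mbox{for }1<t\le T .
\]
We fix $T$ large and $\eps_1$ small, so that $X_0(T)\le\eta/4$. Again by \eqref{tail} and Gronwall's lemma, $|u_0|+R_1$ is bounded on $[0,t_0]$ by a constant independent of $t_0\le T+1$. Part iii) of Theorem~\ref{thm:regularity} gives $X_0(t_0)\le\eta/4+C(t_0-T)^{1/2}$. We fix $t_0$ so that this is at most $\eta/2$. Finally, $u_0(t_0)\ge U$ and $f_0(t)=W(t)-W(t_0)$. Thus \eqref{occupation} holds almost surely on $\Omega_1\cap\Omega_2$.

Next we bound the probability of this event from below. On $\{\|u(0)\|\le K\}$, the process $u_0-\phi$ is the sum of $W$ and of the integral of an adapted drift. Until $|u_0-\phi|$ reaches $\eps_1$, this drift is bounded on $[0,t_0]$ by a deterministic constant, by the same Gronwall estimate. We remove the stopped drift by Girsanov's theorem. Under the new measure, $\Omega_1$ has probability at least $\frac12\Prob(\sup_{[0,t_0]}|W|<\eps_1)$. The density has second moment at most $C$, so the Cauchy--Schwarz inequality gives $\Prob(\Omega_1)\ge\kappa$. Since $\Omega_2$ is independent of $\Omega_1$, we get $\Prob(\Omega_1\cap\Omega_2)\ge\kappa$.

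Let $j'$ be the even number in $\{j,j+1\}$. By stationarity and \eqref{occupation},
\[
S_p(j)\ge\E\int_{t_0}^{t_0+1}|u_{j'}|^p\ge\kappa\,\Prob(\Omega_1\cap\Omega_2)\,k_j^{-1-(p-1)h}.
\]
This is the lower bound. Together with $S_2(j)\le Ck_j^{-2/3}$, it gives \eqref{flatness}.
\end{proof}

\begin{remark}
The constants are the same for all limits. Hence, for each $j$, the lower bounds also hold for the $\liminf$ as $\nu\to0$ along any family of viscous stationary solutions.
\end{remark}

\begin{remark}
Let $\alpha=\beta$. Then $h_0=\log\cosh(\log\lambda)/(2\log\lambda)$, and $h_0<1/3$ is equivalent to $\lambda^{1/3}+\lambda^{-5/3}<2$. This holds for $1<\lambda\le7$, by convexity in $\log\lambda$. With two variables per octave, that is $\lambda=\sqrt2$, we get $h_0=\log_23-\frac32<0.09$. For small $\delta$, the flatness $S_4(j)/S_2(j)^2$ then grows at least like $k_j^{0.06}$. Finally, $h_0\to0$ as $\lambda\to1$. So for every $p>3$ some model in \eqref{coefficients} violates Kolmogorov's law at order $p$.
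\end{remark}

\end{document}
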